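# The Lorentzian Lichnerowicz conjecture for connected groups on real-analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed real-analytic Lorentzian manifold of dimension at least three is conformally flat whenever the identity component of its conformal group is essential. This was previously known in dimension three. In particular, the Lorentzian Lichnerowicz conjecture for conformal vector fields holds for real-analytic metrics in every dimension.

## 1. Introduction

A group of conformal transformations is *essential* if it preserves no smooth metric in the conformal class. By the Ferrand–Obata theorem, the round sphere is the only closed Riemannian manifold with essential conformal group. In Lorentzian signature there are many essential manifolds that are not conformally flat. Alekseevsky and Galaev [AG] showed that the simply connected homogeneous ones are plane waves, and [LMZ] extends this to locally homogeneous spaces. The central question is whether any such example, homogeneous or not, can be compact.

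**Lorentzian Lichnerowicz conjecture.** *A closed Lorentzian manifold of dimension $n\ge3$ with essential conformal group is conformally flat.*

The analogue fails in signature $(p,q)$ with $p,q\ge2$ [Fr1]. The best previous results are the following.

* Frances and Melnick [FM2] proved the conjecture for the identity component of the conformal group of an analytic manifold of dimension three.
* Melnick and Pecastaing [MP] proved it for analytic manifolds with finite fundamental group.
* Pecastaing proved it for essential actions of simple Lie groups [P1], with partial results for solvable groups [P2]. Mehidi [Me] treated compact quotients of conformally homogeneous spaces.
* Dumitrescu, Frances, Melnick, Pecastaing and Zeghib [DFMPZ] proved that on a closed analytic Lorentzian manifold that is not conformally flat, every conformal vector field is *locally* Killing for a metric in the class. The global statement is their Conjecture 2. They show by example that local inessentiality does not in general imply global inessentiality.

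We prove the global statement for analytic metrics, with no assumption on the dimension, the topology or the structure of the connected group.

**Theorem A.** *Let $(M,g)$ be a closed connected real-analytic Lorentzian manifold of dimension $n\ge3$ that is not conformally flat. Then $\mathrm{Conf}^0(M,g)$ preserves a smooth metric in the conformal class. In particular, all conformal vector fields are Killing fields of this metric.*

Consequently the Adams–Stuck–Zeghib classification of connected isometry groups [AS, Ze] applies to $\mathrm{Conf}^0(M,g)$. The full conformal group is inessential if it has finitely many components, by averaging. It is also inessential if $\mathrm{Conf}^0$ has a dense orbit, since the invariant metric of volume one is then unique. We do not settle the conjecture for merely smooth metrics, or for general groups with infinitely many components.

**Outline.** For a conformal field $X$ we construct invariant densities near every point. The density $g(X,X)$ and scalar curvature invariants do this outside a closed set. Through that set pass null hypersurfaces along which the curvature has a leading term, a homogeneous tensor field on a Minkowski space (§5). Compact Lorentzian orbits of local symmetries have invariant tubular neighbourhoods. The main step (§6) excludes the remaining, degenerate, orbits. Such an orbit contains an invariant torus. The torus gives the leading term a second translation symmetry, and moving the torus along the resulting conic yields a contradiction.

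We use Gromov's approach to local symmetries [Gr], as do [FM2, MP]. Section 3 is in the spirit of Frances's study of degenerating conformal maps [Fr2]. Boost limits of metrics are familiar from general relativity.

## 2. Preliminaries

Write $f^*g=\lambda_fg$ for a conformal map $f$, and fix an auxiliary Riemannian norm on $M$. "Flat" means conformally flat. Conformal maps and fields of an analytic metric are analytic. We use three known results.

* **Linearization** [FM1, Thm 1.2]. On a connected non-flat analytic Lorentzian manifold of dimension $\ge3$, a local conformal field is analytically linearizable at each zero. It is then homothetic for the metric in the class with constant determinant in the linearizing chart.
* **Extension** [Am]. On a simply connected analytic manifold of dimension $\ge3$, germs of conformal fields extend globally.
* **Riemannian flows** [Ca]. Suppose a nonsingular flow on a closed manifold preserves a Riemannian metric on the normal bundle of its orbits. Then each orbit closure is an embedded torus, on which the orbit foliation is smoothly conjugate to a linear one with dense orbits.

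### 2.1 Densities

A *density of weight $w\in\mathbb Z$* assigns to each metric in the class a function, with $f_{e^{2u}g}=e^{wu}f_g$. A positive invariant density of weight $w\ne0$ gives the invariant metric $f_g^{-2/w}g$.

**Lemma 1.** *A connected group of conformal transformations of $M$ is inessential if, at each point, some smooth invariant density of nonzero weight does not vanish.*

*Proof.* Finite sums of even powers give invariant densities $f_\pm\ge0$ of weights $\pm w$ with no common zero. For small $\delta$, the invariant set $\{f_+f_-<\delta\}$ is the disjoint union of its open subsets $U_\pm$ where $f_\pm>f_\mp$ in the metric $g$. Both are invariant, since the group is connected.

Let $\beta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$, and supported in $[0,\delta)$. Put $u=\beta(f_+f_-)$ on $U_-$ and $u=0$ elsewhere. Then $(1-u)f_++u/f_-$ is smooth, positive and invariant. ∎

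### 2.2 The Cartan connection

In $\mathbb R^{2,n}$ choose null vectors $k,k',L,L'$ with $\langle k,k'\rangle=\langle L,L'\rangle=1$ and all other products zero. Let $G=O(2,n)$, and let $P$ be the stabilizer of the ray $\mathbb R_+k$.

The conformal structure determines a principal $P$-bundle $B\to M$ with a Cartan connection $\omega$ [CS, §1.6]. We call points of $B$ *frames*. A frame identifies $T_xM$ with $\mathfrak g/\mathfrak p\cong k^\perp/\mathbb Rk$, via $\zeta\mapsto\zeta k$. The 1-jet at $x$ of a metric in the class, together with an orthonormal basis, determines a frame. The conformal group acts freely and properly on $B$, since it preserves a parallelism [Ko].

The curvature is an equivariant function $K:B\to\Lambda^2(\mathfrak g/\mathfrak p)^*\otimes\mathfrak p$. Its values annihilate $k$, and $K\equiv0$ if and only if $M$ is flat. Write $D_\zeta$ for differentiation along $\omega^{-1}(\zeta)$. On equivariant functions, $D_\zeta=-\zeta\,\cdot$ for $\zeta\in\mathfrak p$. Put
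$$\Phi^0=K,\qquad \Phi^{r+1}(\zeta)=D_\zeta\Phi^r .$$
These functions take values in representations of $G$.

A conformal field $X$ lifts to $B$. With $\xi=\omega(X)$, the density $\rho=g(X,X)$ corresponds to $\langle\xi k,\xi k\rangle$, and
$$D_\zeta\xi=[\xi,\zeta]+K(\zeta,\xi),\qquad D_\zeta\rho=-2\langle\zeta k,\xi^2k\rangle. \tag{1}$$

Let $(u\wedge v)z=\langle v,z\rangle u-\langle u,z\rangle v$. Let $E=\{L,L'\}^\perp$, a Minkowski space containing $k$, and put $\hat u=L\wedge u$ for $u\in E$. We call the eigenvalues of $\varepsilon=L\wedge L'$ in a representation *grades*, and write $\Phi^r_i$ for the component of grade $i$. Thus
$$\mathfrak g^{-1}=L'\wedge E,\qquad \mathfrak g^0=\mathbb R\varepsilon\oplus\mathfrak o(E),\qquad \mathfrak g^1=\hat E .$$
Set $\mathfrak q=\mathfrak g^0\oplus\mathfrak g^1$, and write $\omega^i$ for the $\mathfrak g^i$-part of $\omega$.

An element $\mathsf g=(\gamma,R)$ of $G^0=\mathbb R^*\times O(E)$ multiplies $L$ by $\gamma$ and acts on $E$ by $R$. It acts on $\mathfrak g^1\cong E$ by $\mathsf g\cdot u=\gamma Ru$. The stabilizer of $\mathbb RL$ in $P$ is $P^0P^1$, where
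$$P^0=\{(\gamma,R):Rk\in\mathbb R_+k\},\qquad P^1=\{\exp\hat u:u\perp k\}.$$
For spacelike $e\in E\cap k^\perp$, the element $\hat e$ acts on the tangent space as an infinitesimal null rotation.

## 3. Collapsing sequences

Let $W$ be the Weyl tensor if $n\ge4$, and the Cotton tensor if $n=3$. For $n\ge4$ and a null vector $\zeta$, let $W_\zeta$ be the self-adjoint endomorphism of $\zeta^\perp/\mathbb R\zeta$ induced by $W(\cdot,\zeta)\zeta$. Put
$$F(\zeta)=(\operatorname{tr}W_\zeta^2)^{1/4}.$$
This function is continuous and conformally invariant, and $F(t\zeta)=|t|F(\zeta)$. It vanishes on the whole null cone at $x$ only if $W_x=0$, because a curvature tensor that vanishes on all degenerate planes has constant curvature [ON, Ch. 8].

Let $f$ be conformal, $\Upsilon=\frac12d\log\lambda_f$, and let $S$ be the Schouten tensor. Then
$$(\nabla_\zeta df)\zeta'=df\big(\Upsilon(\zeta)\zeta'+\Upsilon(\zeta')\zeta-g(\zeta,\zeta')\Upsilon^\sharp\big),\tag{2}$$
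$$\nabla\Upsilon=S-f^*S+\Upsilon\otimes\Upsilon-\tfrac12g(\Upsilon,\Upsilon)g.$$
This closed system has two consequences.

* **(a)** A bound on $(df,\Upsilon)$ at a point bounds all derivatives of $f$ on a ball whose radius depends only on that bound.
* **(b)** Along a null geodesic $\sigma$, the function $u=\Upsilon(\dot\sigma)$ satisfies $\dot u=u^2+(S-f^*S)(\dot\sigma,\dot\sigma)$. Since $u$ does not blow up, a bound on $df(\dot\sigma)$ over $[-\delta,\delta]$ bounds $u(0)$.

**Proposition 2.** *Let $M$ be a closed smooth Lorentzian manifold, $f_l\in\mathrm{Conf}(M)$ and $x_l\to x$. If $d_{x_l}f_l$ is bounded and $\lambda_{f_l}(x_l)\to0$, then $W_x=0$.*

*Proof.* Take all limits along a fixed nonprincipal ultrafilter. The map $J=\lim d_{x_l}f_l:T_xM\to T_yM$ has isotropic image, so its rank is at most one. If $n=3$, then $W_x=J^*W_y=0$, because $W$ is skew in two arguments.

Let $n\ge4$ and suppose $W_x\ne0$. Since $F\circ J=F$, the image of $J$ is spanned by a null vector $\eta$ with $F(\eta)>0$. Let $N$ be the set of points $z$ for which there are $z_l\to z$ such that $d_{z_l}f_l$ converges to a map $J_z$ with image $\mathbb R\eta$.

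Let $z\in N$. The identity $F\circ J_z=F$ bounds $J_z$ independently of $z$. The adjoint of $J_z$ also has isotropic image, so $\ker J_z$ is a degenerate hyperplane. Take a null vector $\zeta\notin\ker J_z$ of norm one, and null geodesics $\sigma_l$ through $z_l$ with $\dot\sigma_l(0)\to\zeta$.

The initial direction of the null pregeodesic $f_l\sigma_l$ tends to $\mathbb R\eta$. Near that direction $F$ is comparable to the norm, and $F(df_l\dot\sigma_l)=F(\dot\sigma_l)$ is bounded. So $f_l\sigma_l$ has bounded speed while its direction stays near $\mathbb R\eta$, and hence on an interval $[-\delta,\delta]$. These bounds are independent of $z$ and $\zeta$.

Apply (b) to a basis of such vectors $\zeta$, and then apply (a). On a ball about $z$ of uniform radius, $f_l$ converges smoothly to a map $f$ satisfying (2). By (2), $df$ has rank one and its image is parallel along $f$. So $f$ is a submersion onto a short arc of the geodesic tangent to $\eta$, and within this ball $N=f^{-1}(y)$.

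As the radius is uniform, $N$ is a nonempty compact degenerate hypersurface, and $f_l\to y$ uniformly on $N$. Some $f_l(N)$ therefore lies in a chart carrying a function with timelike gradient. At a maximum of this function on $f_l(N)$ the tangent hyperplane is spacelike, a contradiction. ∎

**Standing assumptions for the rest of §§3–6.** $M$ is as in Theorem A, and $X$ is a conformal field whose flow $\phi^t$ is not relatively compact. Thus $\phi^t$ acts properly on $B$. Put $Z=\{\rho=0\}$.

**Lemma 3.** *We have $\rho\ge0$. Near each zero, $X$ is Killing for an analytic metric in the class, and its linear part is the commuting sum of a nonzero null rotation and an elliptic element.*

*Proof.* Suppose $X$ is timelike on an open set. The map $d_x\phi^t$ sends the causal diamond between $0$ and $X_x$ onto the diamond between $0$ and $X_{\phi^tx}$. So $d\phi^t$ is locally uniformly bounded on that set, and by (b) so is $\Upsilon$. By properness, $\lambda_{\phi^t}(x)$ is not bounded away from $0$. Proposition 2 gives $W=0$ on the open set, so $M$ is flat by analyticity, a contradiction.

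At a zero, linearize $X$ as $\beta\,\mathrm{id}+\Lambda$ with $\Lambda\in\mathfrak o(1,n-1)$. Since $\rho\ge0$, the image of this map contains no timelike vector. If $\beta\ne0$, then $\Lambda$ must be semisimple with real eigenvalues $\pm\beta$. In one time direction the linear flow is then bounded and has $\lambda\to0$, so Proposition 2 again gives flatness. Hence $\beta=0$, and $\Lambda$ has no hyperbolic part. By properness $\Lambda$ is not elliptic. ∎

Call a frame $b$ over $x\in Z$ *adapted* if either $X_x\ne0$ and $\xi(b)k\in\mathbb RL$, or $X_x=0$ and the nilpotent part of $\xi(b)$ has the form $\hat e$.

Adapted frames form a closed principal $P^0P^1$-subbundle of $B|_Z$. Only continuity at a zero needs checking. In the frames of the Killing metric of Lemma 3, $\xi k$ is the vector $X$, with no component along $k$. The image of $\Lambda$ contains exactly one null line, the one fixed by its null rotation. Null values of $X$ therefore converge in direction to that line.

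## 4. Minimal orbits and scalar invariants

A *symmetry* is a local conformal field commuting with $X$. A set is *saturated* if it is invariant under the flows of all symmetries. A *minimal orbit* is a minimal nonempty closed saturated set. Every nonempty closed saturated set contains one.

Call $x\in Z$ *parabolic* if there is a symmetry $Y$, Killing for an analytic metric in the class near $x$, and an adapted frame $b$ of that metric over $x$, such that $\omega_b(Y)=\hat e$ with $e\perp k$ spacelike. In that case $[\xi(b),\hat e]=0$. Hence $\xi(b)$ commutes with $\hat e^2$, a nonzero multiple of $L\otimes L$, and so $\xi(b)L=0$.

**Lemma 4.** *A minimal orbit $O$ is a closed connected submanifold whose tangent spaces are spanned by symmetries. All zeros of $X$ are parabolic. If $O\subset Z$ and $X\ne0$ on $O$, then the points of $O$ are parabolic, and there is a positive density of weight one along $O$ invariant under symmetries.*

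*Proof.* Let $\Xi^r$ collect $K$, $\xi$ and their $D$-derivatives up to order $r$. Fix $b$ over $O$. The points of $O$ over which $\Xi^r$ lies in the closure of $P\cdot\Xi^r(b)$ form a closed saturated set, which must be $O$. This holds for every such $b$, and orbits of algebraic groups are locally closed. So over $O$ the map $\Xi^r$ takes values in a single $P$-orbit.

For large $r$ the stabilizer of $\Xi^r(b)$ is a fixed group $H$, of finite index in an algebraic group. Hence
$$B_O=\{b':\Xi^r(b')=\Xi^r(b)\text{ for all }r\}$$
meets every fibre over $O$ and is a principal $H$-bundle over its image.

By analyticity, for $b'\in B_O$ the map $\exp_b\zeta\mapsto\exp_{b'}\zeta$ preserves $\omega$ and $X$. So the analytic set $B_O$ is locally homogeneous, hence smooth, and its tangent vectors are values of symmetries. By minimality, $O$ is a component of $B_O/H$.

At any frame, the Lie algebra $\mathfrak h$ of the stabilizer of all $\Xi^r$ likewise consists of the symmetries vanishing at the base point. It contains the Jordan components of its elements. At a zero of $X$ it contains the nilpotent part of $\xi$, so zeros are parabolic.

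Now let $O\subset Z$ with $X\ne0$ on $O$, and let $x$ be the base point of $b$. The flow preserves $B_O$, so $H$ is noncompact. The kernel of its action on $T_xM$ is unipotent, and is trivial by linearization. So $H$ embeds as a closed subgroup of the stabilizer $(\mathbb R_+\times O(n-2))\ltimes\mathbb R^{n-2}$ of the null vector $X_x$. We make two observations.

*(i) If $H\not\subset O(T_xM)$, then $n\ge4$ and $F(X)\ne0$ on $O$.* In this case $\mathfrak h$ contains a diagonal linear field with eigenvalues $0,1,\dots,1,2$. Its backward flow converges to the projection onto its zero set, which is the local $X$-orbit of $x$. If $n=3$ or $F(X)=0$, invariance of $W$ or $F$ gives $W=0$ near $x$.

*(ii) If $H$ contains a nontrivial null rotation and $n\ge4$, then $F(X)=0$.* The $l$-th iterate of a generic null vector is asymptotic to a nonzero multiple of $l^2X_x$, while $F$ is invariant.

Suppose $H$ contains no null rotation. Then it is conjugate into $\mathbb R_+\times O(n-2)$, and (i) applies. Up to bounded factors, $d_x\phi^t$ is $\mathrm{diag}(1,\mu_t,\dots,\mu_t,\mu_t^2)$, and $\log\mu_t$ is unbounded. Proposition 2, applied to $\phi^t$ or its inverse, gives a zero of $W$ on $O$. This contradicts (i).

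So $\mathfrak h$ contains a linear null rotation $Y$. By (i) and (ii), $H\subset O(T_xM)$, which gives the invariant density.

Finally, take a frame of the Killing metric of $Y$ with $\omega(Y)=\hat e$. Then $\xi L=0$, and $\xi k=\delta k+\delta'L$ with $\delta'\ne0$. Since $\rho\ge0$, we have $D\rho=0$ at this frame. Then (1) gives $\delta\delta'=0$, so the frame is adapted. ∎

Let $\mathcal N$ be the common zero set of all smooth densities of negative weight that are invariant under all local conformal maps. For $j\ge1$ put
$$B_j=\{b\in B:\Phi^r_i(b)=0\text{ for all }r\text{ and all }i<j\}.$$
This set is closed and $P^0P^1$-invariant.

**Lemma 5.** *Adapted frames over a parabolic point $x\in\mathcal N$ lie in $B_1$.*

*Proof.* Let $g$ be the Killing metric of $Y$, and use its normal coordinates at $b$. The elements $\hat e,\varepsilon,L'\wedge e$ span a copy of $\mathfrak o(1,2)$. The Taylor coefficients of $g$ are killed by $\hat e$. So they have only nonnegative grades, and their parts of grade zero are $\mathfrak o(1,2)$-invariant.

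These parts define an analytic metric $g_0$, the coefficientwise limit of $g$ in the coordinates of $b\exp(t\varepsilon)$ as $t\to\infty$. If $g_0$ is flat, then $e^{-t\varepsilon}\Phi^r(b)\to0$ for all $r$, so $b\in B_1$.

Suppose $g_0$ is not flat. We construct a natural conformal density $I$ of negative weight with $I[g_0](0)\ne0$. Since $I[g](x)=I[g_0](0)$, this contradicts $x\in\mathcal N$.

Choose a nearby point where $W[g_0]\ne0$ and whose $\mathbb R^{1,2}$-component is spacelike. There $W[g_0]$ is fixed by a one-parameter group of boosts. Use a Euclidean norm for which these boosts are symmetric and the spatial rotations are orthogonal. Then $W$ is orthogonal to $\mathfrak o(1,n-1)\cdot W$: root vectors change the boost eigenvalue, and rotations are skew. By the Kempf–Ness theorem [KN], the complex orbit of $W$ is closed, so an invariant polynomial separates it from $0$.

Hence some complete contraction $f$ of copies of $W$ is not identically zero for $g_0$. Taking a power, assume its weight $w$ is less than $-n$. Let $f_0$, of degree $r$, be the leading Taylor term of $f[g_0]$ at $0$. It is $\mathfrak o(1,2)$-invariant.

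Let $\mathbb D$ be Thomas's conformally invariant tractor operator [BEG], and put $I=\langle\mathbb D^rf,\mathbb D^rf\rangle$, of weight $2w-2r$. Each term of $I$ is quadratic in $f$ and contains $2r$ derivatives in total, with curvature counting as two. So $I[g_0](0)$ equals the same expression for the density $f_0$ on Minkowski space.

There, $\mathbb D^rf_0$ is a nonzero multiple of $\partial^r\tilde f$, where $\tilde f$ is the unique formal harmonic extension of $f_0$, homogeneous of degree $w$, off the null cone of $\mathbb R^{2,n}$ [ČG]. Take coordinates $(t,z,s)$ with metric $2\,dt\,ds+dz^2$. By homogeneity and uniqueness,
$$\tilde f=\sum_i t^{w-r+i}s^iq_i(z),$$
where the $q_i$ are $\mathfrak o(1,2)$-invariant homogeneous polynomials of degree $r-2i$, not all zero. The Taylor term of degree $r$ at $(1,0,0)$ is
$$\sum_i\binom{w-r+i}{i}\big((t-1)s\big)^iq_i(z)\ne0 .$$
This is a real polynomial in the quadratic forms of $\mathbb R^{1,1}$ and $\mathbb R^{1,2}$ and in the remaining spacelike coordinates. Multiplying the two timelike coordinates by $\sqrt{-1}$ turns it into a nonzero real polynomial on Euclidean space. So its contraction with itself is positive, and $I[g_0](0)\neq0$. ∎

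## 5. The leading term of the curvature

By analyticity, the flows of $\omega^{-1}(\zeta)$, $\zeta\in\mathfrak q$, preserve each $B_j$. On $B_1$,
$$K(\mathfrak q,\mathfrak q)\subset\mathfrak g^1,\qquad K(\mathfrak q,\mathfrak g^1)=0.\tag{3}$$
So on $B_1$ all iterated brackets of these fields lie in $\omega^{-1}(\mathfrak q)$. By Nagano's theorem [Na], $B_1$ is a union of integral manifolds of $\omega^{-1}(\mathfrak q)$, which we call *leaves*.

On a leaf, $\omega^0$ satisfies the Maurer–Cartan equation. A path $b(s)$ in a leaf has a *development* $\mathsf g_s\in G^0$, defined by $\mathsf g_0=1$ and $\mathsf g_s^{-1}\dot{\mathsf g}_s=\omega^0(\dot b)$. Since $M$ is not flat, each $b\in B_1$ lies in $B_j\setminus B_{j+1}$ for a unique $j=j(b)$. This integer is constant on leaves.

**Lemma 6.** *To each $b\in B_j\setminus B_{j+1}$ is attached a nonzero analytic germ $\psi_b=\psi_{-2}+\psi_{-3}$ along the ray $\mathbb R_+k\subset E$, with the following properties.*

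1. *$\psi_i$ takes values in $\Lambda^2(\mathfrak g^1)^*\otimes\mathfrak g^{i+2}$ and is homogeneous of degree $i-j$. Its Taylor coefficients at $k$ are linear in the $\Phi^r_j(b)$.*
2. *For null $y$, the element $\exp(-\hat y)\psi_b(y)$ has no component of grade greater than $j$.*
3. *Right multiplication by $P^1$ does not change $\psi_b$. If $b'=b\,(\gamma,R)$ with $(\gamma,R)\in P^0$, or if $b'$ ends a short leaf path from $b$ whose development ends at $(\gamma,R)$, then $\psi_{b'}(y)=\gamma^{-j}R^{-1}\psi_b(Ry)$.*
4. *If $\Phi_j^{r+1}(b)(\hat u)=0$ for all $r$, then $\partial_u\psi_b=0$.*

*Proof.* We have $[D_\zeta,D_{\zeta'}]=D_{[\zeta,\zeta']}-D_{K(\zeta,\zeta')}$. In the resulting relations among the $\Phi^r(b)$, the last term contributes only in grades $\ge2j>j$. So the $\Phi^r_j(b)$ are the iterated left-invariant derivatives at $1$ of a formal function $\kappa$ on $G$. In exponential coordinates $\kappa$ is a subseries of the Taylor series of $K\circ\exp_b$, so it converges.

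The function $\kappa$ is $\mathfrak p$-equivariant with values in $\Lambda^2(\mathfrak g/\mathfrak p)^*\otimes\mathfrak p$, since these conditions respect grades. Thus $\tilde\kappa(hk)=h\,\kappa(h)$ defines a function on the null cone of $\mathbb R^{2,n}$ near $k$, homogeneous of degree $0$. Purity of grade says that
$$\tilde\kappa_i(e^{t\varepsilon}z)=e^{(i-j)t}\tilde\kappa_i(z).$$

Write $z=z_+L+y+z_-L'$, so that $2z_+z_-=-\langle y,y\rangle$. As coordinates on the cone use $z_\pm$ and all components of $y$ except the one along $k'$. Only monomials $z_+^pz_-^q$ with $p-q=i-j$ occur in $\tilde\kappa_i$. So $\Psi_i=z_-^{\,i-j}\tilde\kappa_i$ is an analytic function of $y$ alone. It is homogeneous of degree $i-j$, and for $i>j$ it vanishes on null vectors.

The sum $\Psi(y)=\sum_i\Psi_i(y)$ is the value of $\tilde\kappa$, extended by the displayed rule, at
$$\exp(-\hat y)L'=L'+y-\tfrac12\langle y,y\rangle L .$$
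Define $\psi_b(y)=\exp(\hat y)\Psi(y)$. The stabilizer of $\mathbb RL'$ in $\mathfrak g$ is $\mathfrak g^{-1}\oplus\mathfrak g^0$, which gives (1). Property (2) was noted above.

The group $P^1$ does not change the $\Phi^r_j$. Along a leaf, $d\Phi^r_j=\Phi_j^{r+1}(\omega^0)$. So, by equivariance in the first case of (3) and by analyticity in the second, $\tilde\kappa_{b'}(z)=\mathsf g^{-1}\tilde\kappa_b(\mathsf gz)$ with $\mathsf g=(\gamma,R)$. This gives (3).

The hypothesis of (4) says that the derivative of $\kappa$ along the right-invariant field $\hat u$ vanishes to infinite order at $1$. So $\tilde\kappa$ is equivariant under $\exp(t\hat u)$, which means that $\psi_b(y-tu)=\psi_b(y)$. ∎

Let $m=m(b)\ge0$ be the least integer for which
$$T_b=\big(\partial^m\psi_{-2}(k),\ \partial^{m-1}\psi_{-3}(k)\big)\ne0,$$
with the convention $\partial^{-1}=0$. Put $d=j+m+2$ and
$$U_b=\{u\in E:\partial_u\psi_b=0\}.$$
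Both derivatives in $T_b$ are homogeneous of degree $-d$. In particular $k\notin U_b$.

A boost with eigenvalues $e^{\pm t}$ on $E$ acts on the values of $\psi$ with eigenvalues between $e^{-2|t|}$ and $e^{2|t|}$. Therefore
$$\|R\|^{-(d-j)}|T|\lesssim|R^{-1}T|\lesssim\|R\|^{d-j}|T|\qquad(R\in O(E)).\tag{4}$$

Suppose a leaf path from $b$ has development $(\gamma_s,R_s)$ with $R_sk\in\mu_s(k+U_b)$, where $\mu_s>0$. Applying Lemma 6(3) along the path shows that $m$ is constant and
$$U_{b(s)}=R_s^{-1}U_b,\qquad T_{b(s)}=\gamma_s^{-j}\mu_s^{-d}R_s^{-1}T_b.\tag{5}$$
The same formulas hold for right multiplication by $P^0$.

Fix a polynomial $Q$. Let $\mathcal S=\mathcal S_Q$ be the set of points of $Z$ whose adapted frames lie in $B_1$, satisfy $\xi L=0$, and give $\xi$ the characteristic polynomial $Q$. It is compact and saturated. In these frames write $\xi=A+\hat v$, with $A\in\mathfrak o(E)$ and $Ak=0$.

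**Lemma 7.** *Over $\mathcal S$, the element $A$ is elliptic. Let $a$ be the orthogonal projection of $v$ onto $\ker A$. Then:*

1. *The vector $a$ is continuous and nonzero, and $\xi k=\langle a,k\rangle L$. At zeros of $X$ it is spacelike.*
2. *Along a leaf path with $R_sk\in\ker A$, the frames stay adapted and over $\mathcal S$ wherever $\langle a,R_sk\rangle\ne0$, and $a$ becomes $\mathsf g_s^{-1}\cdot a$. The same rule holds for $P^0$, and $P^1$ fixes $a$.*
3. *$a\in U_b$.*
4. *If $X_x\ne0$ and $Y$ is a symmetry, then either $\omega_b(Y)\in\mathfrak q$, or $a$ is null and $g(X_x,Y_x)\ne0$.*

*Proof.* By (1) and (3), along any leaf path the condition $\xi L=0$ persists and $A$ becomes $R_s^{-1}AR_s$.

At zeros, $A$ is elliptic by Lemma 3. Suppose $X_x\ne0$ and $A$ is not elliptic. Since $Ak=0$, there is $z\perp k,k'$ with $Az=k$. Follow a leaf path with $R_sk=k+sz-\frac12s^2\langle z,z\rangle k'$. Then $\rho=\langle AR_sk,AR_sk\rangle=O(s^4)$, while the $L$-component of $\xi^2k$ is $s\langle v,k\rangle+O(s^2)$. By (1), this violates the inequality $|D\rho|^2\le C\rho$, which holds locally for nonnegative smooth functions. So $A$ is elliptic.

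The spectrum of $A$ is fixed by $Q$, so $\ker A$ varies continuously. This gives the first assertion. Along the paths in the second assertion we have $A\in\mathfrak p$, so $K(\mathfrak q,\xi)=0$ by (3). The rule then follows from (1).

Multiplying $b$ by an element of $P^1$, we may assume $\xi=A+\hat a$. The components of grades $j$ and $j+1$ of $D_\xi\Phi^r=0$ read
$$A\cdot\Phi^r_j=0,\qquad\Phi_j^{r+1}(\hat a)=A\cdot\Phi^r_{j+1}.$$
So $\Phi^{r+1}_j(\hat a)$ lies in both the kernel and the image of the semisimple operator $A$. It therefore vanishes, and Lemma 6(4) gives $a\in U_b$.

For the last assertion let $\zeta=\omega_b(Y)$, with grade $-1$ part $L'\wedge u$ and grade $0$ part $\zeta^0$. Since $D_\zeta\xi=0$, equation (1) gives $[\xi,\zeta]=-K(\zeta,\hat a)\in\mathfrak g^1$. Hence $Au=0$ and $[A,\zeta^0]+[\hat a,L'\wedge u]=0$. The second summand commutes with $A$, so both summands vanish. This means $\langle a,u\rangle=0$ and $a\wedge u=0$. If $u\ne0$, then $a$ is null and $\langle u,k\rangle\ne0$, so $g(X_x,Y_x)\ne0$. ∎

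## 6. Excluding degenerate orbits

### 6.1 Tubes around Lorentzian orbits

Let $O\subset\mathcal S$ be a minimal orbit of Lorentzian signature. By Lemma 3 the zero set of $X$ is a degenerate submanifold, and it is saturated. So $X\ne0$ on $O$. By Lemma 7(4), $O$ lies in the compact set $\{\langle a,a\rangle=0\}\subset\mathcal S$, which contains no zero of $X$.

Lemma 4 fixes the scale of the metric along $O$. Requiring $O$ to have zero mean curvature fixes its 1-jet along $O$. The Cartan exponential map in the corresponding frames identifies a small disc bundle in the positive definite normal bundle with a tube around $O$.

By the extension theorem, a symmetry defined near a point of the tube extends to the part of the tube over a small ball in $O$. It is tangent to $O$, and so it preserves the whole construction. We obtain two objects invariant under all symmetries:

* a positive density of nonzero weight on the tube, from the volume element of the normal bundle;
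* a smooth radial cutoff function $\chi_O$, supported in the tube and equal to $1$ on $O$.

Choose all these tubes disjoint from a fixed neighbourhood of the zeros of $X$. Put $\Omega=\bigcup_O\{\chi_O\ne0\}$, an open saturated set.

**Proposition 8.** *$\mathcal S\subset\Omega$. In particular, $X$ has no zero in $\mathcal S$.*

The proof occupies the rest of this section. Suppose $\mathcal S\setminus\Omega\neq\emptyset$.

### 6.2 An extremal set

The function $j$ is upper semicontinuous, so it attains a maximum on $\mathcal S\setminus\Omega$. From now on $j$ denotes this maximum, and $\mathcal S'$ the compact set where it is attained.

The set $\mathcal S'$ contains points with $X\ne0$. Indeed, starting from a zero, follow a short leaf path with $R_sk\in\ker A$ and $\frac d{ds}R_sk|_{s=0}=a$.

On $\mathcal S'$ the function $m$ is upper semicontinuous, hence bounded. From now on $m$ denotes its maximum on $\mathcal S'\cap\{X\ne0\}$, and $\mathcal A$ the saturated subset of $\mathcal S'\cap\{X\ne0\}$ where it is attained.

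Since $P^1$ is contractible, there is a closed smooth $P^0$-invariant submanifold $\Sigma\subset B$ such that $\Sigma\times P^1\to B$ is a diffeomorphism. We call $(a,T)$ the *data* of an adapted frame over $\mathcal A$.

**Lemma 9.** *The adapted frames in $\Sigma$ over $\mathcal A$ whose data lie in a compact subset of $\{\langle a,k\rangle\ne0,\ T\ne0\}$ form a compact set.*

*Proof.* Take a sequence $b_l$ of such frames. After passing to a subsequence, choose $h_l=(\gamma,R)\in P^0$, with $Rk=\mu k$, so that $b_lh_l$ converges to an adapted frame over $\mathcal S'$. We omit the index $l$. Then $\gamma^{-1}R^{-1}a$ has a nonzero limit, and $\gamma^{-j}\mu^{-d}R^{-1}T$ is bounded.

The plane spanned by $a$ and $k$ is uniformly timelike, so
$$\|R\|\asymp\max(|R^{-1}a|,|R^{-1}k|)\asymp\max(|\gamma|,\mu^{-1}).$$
By (4), $|\gamma|^j\mu^d\|R\|^{d-j}\gtrsim1$. Hence $|\gamma|\mu\gtrsim1$, and $\|R\|\asymp|\gamma|$.

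If the limit lies over a zero, then $\gamma^{-2}\langle a,a\rangle$ has a positive limit, so $\gamma$ is bounded. Otherwise $\gamma^{-1}\mu\langle a,k\rangle$ has a nonzero limit, so $\mu\asymp|\gamma|$. In this case the limit of the tensors is nonzero, by maximality of $m$. Then (4) gives $|\gamma|^{j+d}\lesssim|\gamma|^{d-j}$, and again $\gamma$ is bounded.

So $h_l$ is bounded and $b_l$ subconverges. The data of the limit show that it lies over $\mathcal A$. ∎

Call an adapted frame in $\Sigma$ over $\mathcal A$ *normalized* if
$$a=k'+ck\ \text{ for some }c\in\mathbb R,\qquad|T|=1 .$$
Here the norm is induced by the Euclidean product that makes $k,k'$ orthonormal and agrees with $\langle\,,\rangle$ on their orthogonal complement.

The first condition determines the frame up to $O(n-2)$ and the elements $\mathsf d_\mu=(\mu,R_\mu)$, $\mu>0$. Here $R_\mu$ is the boost $k\mapsto\mu k$, $k'\mapsto\mu^{-1}k'$. The element $\mathsf d_\mu$ multiplies $c$ by $\mu^{-2}$. By (5), it multiplies each boost component of $T$ by a strictly negative power of $\mu$.

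So normalized frames form an $O(n-2)$-bundle over $\mathcal A$, and $c$ is a continuous function on $\mathcal A$, invariant under symmetries. By Lemma 9, the sets $\{|c|\le C\}$ are compact.

### 6.3 Periods

Each $X$-orbit in $\mathcal S\cap\{X\ne0\}$ has, through each adapted frame in $\Sigma$ over it, a unique lift to $\Sigma$ with $\omega(\dot b)\in\mathfrak g^1$. Call such a lift a *generator*. The quantities $A$, $a$ and $\psi$ are constant along it. The *period* $p\in E$ of a generator segment is defined by $\hat p=\int\omega(\dot b)$.

If the segment runs from $b_0$ over $x$ to $b_1$ over $\phi^tx$, then
$$\phi^t(b_0)=b_1\exp(t\hat a-\hat p)\exp(tA'),\qquad\langle p-ta,k\rangle=0.\tag{6}$$
Here $A'=\xi(b_0)-\hat a$ is $P^1$-conjugate to $A$, commutes with $\hat a$, and kills $L$ and $\ker A$. To prove (6), note that the path $\phi^t(b_0)\exp(-tA')$ has $\omega$-velocity $\hat a$. The generator is this path multiplied by a path $\exp\hat u(t)$ in $P^1$, so $p=ta+u(t)$.

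As $\exp(tA')$ is bounded, (6) and properness imply:

**(∗)** *If $b_0,b_1$ range in a compact set of frames over $\mathcal A$, and $p$ stays within bounded distance of $\mathbb Ra$, then $t$ is bounded.*

Let $b(s,v)$, $0\le v\le1$, be a family of generator segments in a leaf, whose $s$-curves have development $\mathsf g_s$. The structure equation and (3) give
$$\frac d{ds}\big(\mathsf g_s\cdot\hat p(s)\big)=\mathsf g_s\cdot\big[\omega^1(\partial_sb)\big]_{v=0}^{v=1}.\tag{7}$$

### 6.4 A second translation symmetry

Choose a minimal orbit $O$ in a level set of $c$, **taking $c=0$ if $c$ vanishes anywhere on $\mathcal A$**. Since $O\cap\Omega=\emptyset$, it is not Lorentzian. So it is degenerate with kernel $\mathbb RX$.

By Lemma 7(4), the bundle of adapted frames over $O$ is tangent to the leaves. By Lemma 4, $X$ is a Riemannian flow on $O$. Carrière's theorem gives a torus $\mathbb T\subset O$ on which a positive multiple $V$ of $X$ generates a linear flow $\theta^\tau$ with dense orbits.

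Over $\mathbb T$, let $\mathcal E$ be the vector bundle with fibre $\mathfrak g^1\cong E$ associated with the adapted frames in $\Sigma$. The form $\omega^0$ defines a flat connection $\nabla$ on $\mathcal E$, for which $a$ is parallel. The form $\omega^1$ defines an $\mathcal E$-valued 1-form $\alpha$, and $\iota_Vd^\nabla\alpha=0$ by (3).

**Lemma 10.** *There is a parallel section $a'$ of $\mathcal E$ such that generator segments over $\mathbb T$ of $\theta$-duration $\tau$ have period $\tau a'+O(1)$. Moreover $a'\notin\mathbb Ra$, and $a'\in U_b\cap\ker A$.*

*Proof.* Let $\theta^\tau$ act on $\mathcal E$-valued forms using parallel transport along orbits. This action is uniformly bounded, because $\theta$ is linear and generators preserve normalized frames.

The period is the section $p_\tau=\int_0^\tau(\theta^v)^*\alpha(V)\,dv$. Cartan's formula gives
$$\nabla p_\tau=(\theta^\tau)^*\alpha-\alpha=O(1).$$
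By Arzelà–Ascoli, the uniform distance from a section $p$ to the finite-dimensional space of parallel sections is at most $C\sup|\nabla p|$. So $p_\tau=q_\tau+O(1)$ with $q_\tau$ parallel.

The cocycle identity gives $q_{\tau+\tau'}=q_\tau+q_{\tau'}+O(1)$. Since $q_\tau$ is locally bounded in $\tau$, it follows that $q_\tau=\tau a'+O(1)$. By (∗), $a'\notin\mathbb Ra$.

Along a generator segment, $\Phi^r_{j+1}$ changes by $\Phi_j^{r+1}(\hat p)$, and $\xi$ changes by $\widehat{Ap}$. Both changes are bounded, since the generator stays in a compact set. Dividing by $\tau$ and using Lemma 6(4) gives $a'\in U_b\cap\ker A$. ∎

### 6.5 Transport along a conic

Fix a normalized frame $b$ over $\mathbb T$, with data $(a,T)$. Put
$$\Pi=\operatorname{span}(a,a'),\qquad\mathcal C=\{y\in k+\Pi:\langle y,y\rangle=0,\ \langle a,y\rangle>0\}.$$
Since $\Pi\subset U_b$, we have $k\notin\Pi$.

For $\eta\in\mathfrak g^0$, let $\eta^\Sigma$ be the projection of $\omega^{-1}(\eta)$ to $T\Sigma$ along the $P^1$-orbits. It is tangent to the leaves, and $\omega^0(\eta^\Sigma)=\eta$.

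**Lemma 11.** *Let $\mathsf g_s=(\gamma_s,R_s)$, $0\le s\le s_1$, be a smooth path with $\mathsf g_0=1$ and $R_sk\in\mathcal C$. Then the flow of $(\mathsf g_s^{-1}\dot{\mathsf g}_s)^\Sigma$ is defined up to time $s_1$ on the entire generator through $b$. It moves this generator through generators lying in a compact set over $\mathcal A$. A segment of $\theta$-duration $\tau$ becomes a segment of period $\tau\,\mathsf g_s^{-1}\cdot a'+O(1)$.*

*Proof.* Wherever the flow is defined, Lemma 7 and (5) apply. The frames are adapted and lie over $\mathcal S\cap\{X\ne0\}$, with the same $j$ and $m$. Their data are $(\mathsf g_s^{-1}\cdot a,\ \gamma_s^{-j}R_s^{-1}T)$. Flatness of $\omega^0$ shows that generators go to generators.

Suppose the frames lie over $\mathcal A$ for $s<s_*$. By Lemma 9 they stay in a compact set. So the flow extends uniformly, within a compact set, slightly beyond $s_*$. On this larger interval (7) gives the period formula. It remains to show that $\Omega$ is not entered.

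Let $\chi$ be one of the cutoff functions, and let $b_0$ be a transported frame at time $s$. For segments starting at $b_0$,
$$p-t\,a(b_0)=\tau u+O(1),\qquad 0\ne u\in R_s^{-1}\Pi\cap k^\perp .$$
Since $\chi\circ\phi^t=\chi$, equation (6) shows that
$$d\chi(b_0)\circ\exp(-tA')\circ\exp\big(\hat p-t\hat a(b_0)\big)$$
is bounded. Evaluate it on $L'$, using $\exp(\hat z)L'=L'-z-\frac12\langle z,z\rangle L$ and $d\chi(L)=0$. Letting $\tau\to\infty$ gives $d\chi(u)=0$.

The velocity of the transport in $M$ lies in the span of $u$ and $L$. So $\chi$ stays zero. ∎

The curve $\mathcal C$ is smooth. Its tangent line $\Pi\cap y^\perp$ at $y$ is spacelike, because $y\notin\Pi$. So $y$ and $\dot y$ define independent linear forms on $\Pi$, and
$$\vartheta(y)=\langle a',y\rangle/\langle a,y\rangle$$
has no critical point on $\mathcal C$. Follow $\mathcal C$ from $k$ in the direction of decreasing $\vartheta$.

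A forward generator segment has $\langle p,k\rangle>0$, and transport preserves this. Letting $\tau\to\infty$ in Lemma 11 gives
$$\vartheta\ge0\quad\text{along this arc.}\tag{8}$$
In particular $\vartheta$ is bounded on the arc.

The arc cannot end at a finite point $y$. At such a point $\langle a,y\rangle=0$, hence $\langle a',y\rangle=0$, so $y\perp\Pi$. Then $\langle y,k\rangle=0$, which makes $y$ a nonzero multiple of $k$. This contradicts $\langle a,k\rangle=1$. So the arc goes to infinity, and $\Pi$ is degenerate or Lorentzian. There are three cases.

**Case 1: $a$ is not null.** The arc lies on a parabola or a hyperbola. In both cases $\sigma=\langle a,y\rangle\to\infty$ and $|y|\lesssim\sigma^2$.

Choose $R\in O(E)$ with $Ra=a$ and $Rk=y/\sigma$. Then $\|R\|\lesssim\sigma$. Lemma 11, followed by multiplication by an element of $P^0$, gives frames over $\mathcal A$ with data $(a,\sigma^dR^{-1}T)$. By (4), the tensor has norm $\gtrsim\sigma^j\to\infty$.

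Normalizing these frames requires $\mathsf d_\mu$ with $\mu\to\infty$, so $c\to0$. By compactness, $c$ vanishes somewhere on $\mathcal A$. This contradicts the choice of $O$, on which $2c=\langle a,a\rangle\ne0$.

**Case 2: $a$ is null and $\Pi$ is degenerate.** Then $\mathcal C$ is an entire parabola, with $\langle a,y\rangle=1$. The function $\vartheta$ is a nonconstant affine function of its parameter. This contradicts (8).

**Case 3: $a$ is null and $\Pi$ is Lorentzian.** We treat this case now.

### 6.6 The last case

Here $a=k'$. Let $\nu$ span the other null line of $\Pi$. Let $R_s$ be the boost with $R_s\nu=e^s\nu$ and $R_sa=e^{-s}a$ that fixes $\Pi^\perp$. Put
$$\mathsf g_s=(e^s,R_s)=\exp(s\eta).$$
Then $R_sk\in\mathcal C$, so Lemma 11 applies for all $s\ge0$. The transported data are $(a,T_s)$, where $T_s=e^{-js}R_s^{-1}T$.

**Lemma 12.** *$T_s$ has a finite nonzero limit as $s\to\infty$.*

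*Proof.* Decompose the values of $\psi_b$ as $\sum_\beta\psi^\beta$, where $R_s^{-1}\psi^\beta=e^{\beta s}\psi^\beta$. We first show that $\psi^\beta=0$ for $\beta>j$.

Let $y$ be null and near $k$. Since $R_sy\in y+\Pi$, we have $\psi_b(R_sy)=\psi_b(y)$ for small $s$. Apply Lemma 6(2) at $R_sy$, multiply by $R_s^{-1}$, and separate the exponentials. This shows that each $\exp(-\hat y)\psi^\beta(y)$ has only grades $\le j$. Applying $R_s$ again, the same holds for $\exp(-\widehat{R_sy})\psi^\beta(y)$, for all $s$.

Suppose $\beta>j$ and $\psi^\beta(y)\ne0$. Let $\psi_i^\beta(y)$ be its nonzero component of lowest grade. As $s\to\infty$, the grade $\beta$ part of $\exp(-\widehat{R_sy})\psi^\beta(y)$, divided by $e^{(\beta-i)s}$, tends to a nonzero multiple of $\hat\nu^{\beta-i}\psi_i^\beta(y)$. So this vector vanishes.

But $\hat\nu,\eta,L'\wedge a$ form an $\mathfrak{sl}_2$-triple up to scale, and $\psi_i^\beta(y)$ has $\eta$-eigenvalue $i-\beta<0$. The operator $\hat\nu^{\beta-i}$ is injective on that eigenspace, a contradiction.

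The $\Pi$-translates of null vectors fill a neighbourhood of $k$. So $\psi^\beta\equiv0$ for $\beta>j$. The derivative arguments of $T$ factor through $E/\Pi$, on which $R_s$ acts trivially. Hence $T_s=\sum_{\beta\le j}e^{(\beta-j)s}T^\beta$ converges.

If the limit were zero, normalizing the transported frames would require $\mathsf d_\mu$ with $\mu\to0$. The normalized frames have $c=0$, so they subconverge to a frame $b_\infty$ over $\mathcal A$. Their spaces $U$ contain $R_\mu^{-1}\nu$, where $R_\mu$ is the boost of §6.2. Since $\langle\nu,k'\rangle\ne0$, the direction of this vector tends to $\mathbb Rk$. Thus $k\in U_{b_\infty}$, which is impossible. ∎

We now transport the whole torus. In normalized frames, the $O(n-2)$-orbit of $(a',T)$ is constant along generators, hence constant on $\mathbb T$. So the normalized frames over $\mathbb T$ with the given value of $a'$ form a compact smooth principal bundle $\Sigma_{\mathbb T}$. Its structure group commutes with $\eta$. As $a$ and $a'$ are parallel, $\omega^0$ takes values in $\mathfrak o(\Pi^\perp)$ on $\Sigma_{\mathbb T}$.

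Let $\Theta_s$ be the flow of $\eta^\Sigma$. By Lemmas 9, 11 and 12, the sets $\Theta_s(\Sigma_{\mathbb T})$, $s\ge0$, lie in one compact set over $\mathcal A$. On $\Sigma_{\mathbb T}$,
$$\Theta_s^*\omega^0=\mathrm{Ad}(\mathsf g_s^{-1})\,\omega^0=\omega^0 .$$
So $\Theta$ descends to a map $\iota:\mathbb T\times[0,\infty)\to M$ with these properties:

* it sends $X$-orbits onto $X$-orbits;
* its $s$-derivative is bounded;
* the induced maps $T\mathbb T/\mathbb RX\to TM/\mathbb RX$ are uniformly bounded.

Fix $x\in\mathbb T$ and put $z(s)=\iota(x,s)$. Let $\Delta_s$ be the disc of a fixed small radius through $z(s)$ that is normal to $X$ for the auxiliary Riemannian metric. There is $t_0>0$, independent of $s$, such that distinct crossing times of any $X$-orbit with $\Delta_s$ differ by at least $t_0$.

Take a sufficiently small disc $\Delta'\subset\mathbb T\cap\Delta_0$ around $x$. By the third property, the images under $\iota(\cdot,s)$ of its radii have uniformly small length transverse to $X$. So we can slide them along $X$-orbits into $\Delta_s$, keeping $z(s)$ fixed. This gives points $z(x',s)\in\Delta_s$, smooth in $(x',s)\in\Delta'\times[0,\infty)$, with $z(x',0)=x'$. Their $s$-speed is uniformly bounded, because its part transverse to $X$ is bounded and $\Delta_s$ moves with bounded speed.

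The orbit of $x$ returns to $\Delta'$ at infinitely many times $t_1<t_2<\cdots$. Transport the $l$-th return segment, letting its endpoint follow $z(\phi^{t_l}x,s)$. Let $t_l(s)$ be its $X$-duration and $p_l(s)$ its period. The $t_l(s)$ are continuous crossing times of one orbit with $\Delta_s$, so
$$t_l(s)\ge l\,t_0\qquad\text{for all }s\ge0.\tag{9}$$

The frames at both ends move with bounded speed. So (7) gives
$$\dot p_l+\eta\cdot p_l=O(1),$$
uniformly in $l$ and $s$. The element $\eta$ acts on $\mathfrak g^1\cong E$ with eigenvalue $0$ on $a$, eigenvalue $1$ on $\Pi^\perp$, and eigenvalue $2$ on $\nu$. Hence
$$\limsup_{s\to\infty}\operatorname{dist}(p_l(s),\mathbb Ra)\le C,$$
with $C$ independent of $l$. By (∗), $\limsup_{s\to\infty}t_l(s)$ is bounded independently of $l$. This contradicts (9), and proves Proposition 8. ∎

## 7. Proof of Theorem A

**Step 1: every conformal field $X$ is inessential.** If its flow is relatively compact, average a metric over the closure.

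Otherwise, let $Z_\infty$ be the common zero set of all smooth densities of nonzero weight that are invariant under all symmetries. It is closed and saturated, and it is contained in $Z\cap\mathcal N$. If it is nonempty, it contains a minimal orbit. By Lemmas 4 and 5, a point $x$ of this orbit lies in some $\mathcal S_Q$. By Proposition 8, some $\chi_O(x)\ne0$. The product of $\chi_O$ with the density on its tube is then an invariant density that does not vanish at $x$, a contradiction.

So $Z_\infty=\emptyset$, and Lemma 1 applies.

**Step 2: stabilizers of points of $\mathcal N$.** Let $\Gamma=\mathrm{Conf}^0(M,g)$. By Lemmas 4 and 5 and Proposition 8, a conformal field that vanishes at a point of $\mathcal N$ has relatively compact flow.

By Iwasawa's theorem, a connected Lie group is the product of a compact subgroup and finitely many closed one-parameter subgroups isomorphic to $\mathbb R$. So the identity component $\Gamma_x^0$ of the stabilizer is compact for every $x\in\mathcal N$.

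**Step 3: the whole group.** Step 1 and Iwasawa's theorem show that the factors $\lambda_f$, $f\in\Gamma$, are uniformly bounded above and away from zero.

We use the Gauss map, as in [Gr]. Let $q_x$ be the symmetric form $(Y,Y')\mapsto g_x(Y,Y')$ on the Lie algebra of $\Gamma$. It satisfies
$$f\cdot q_x=\lambda_f(x)^{-1}q_{f(x)} .$$
So $\Gamma$ acts by a bounded group on the span of the $q_x$, and preserves a Euclidean norm there. Then $\|q_x\|^2$ is a smooth $\Gamma$-invariant density of weight $4$. If it vanishes nowhere on $\mathcal N$, Lemma 1 completes the proof.

Suppose instead that $q_x=0$ for some $x\in\mathcal N$. Then the orbit of $x$ is totally isotropic, so it has dimension at most one. The compact connected group $C=\Gamma_x^0$ therefore has codimension at most one in $\Gamma$.

If $\Gamma=C$, average a metric over $C$. Otherwise, an $\mathrm{Ad}(C)$-invariant complement to the Lie algebra of $C$ is spanned by a field $X$ that commutes with $C$. Step 1 gives an $X$-invariant metric in the class. Its average over $C$ is $\Gamma$-invariant. ∎
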